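\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\head}[1]{\vskip 3mm\noindent{\bf #1}}

\begin{document}
\title[Loss of $C^1$ Regularity for the 3D Muskat Problem]
{The 3D Muskat Problem: \\ Small Data Loss of $C^1$ Regularity on the Half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Muskat problem for two fluids of different densities in a three-dimensional porous medium with a flat impermeable bottom. In two dimensions, Zlato\v s showed that small interfaces touching the bottom leave $C^{2,\gamma}$ in finite time, while their maximal slopes only decrease. We prove that in three dimensions the breakdown reaches the scale invariant level. Every axisymmetric interface that lies on the bottom near the axis and has a positive height at infinity ceases to be a $C^1$ graph in finite time, however small and smooth it is initially. We also construct solutions that never touch the bottom, start arbitrarily small in any $C^k$, and attain a fixed positive slope. The key result is that a dry disc cannot close while the slope near its center stays below an absolute constant.
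\end{abstract}

\maketitle

\section{Introduction and Main Results} \label{S1}

In the {\it Muskat problem} \cite{Mus}, gravity drives two immiscible incompressible fluids through a porous medium. When their viscosities agree, one can choose units so that
\begin{equation} \label{1.1}
\rho_t+u\cdot\nabla\rho=0, \qquad u=-\nabla P-(0,\rho), \qquad \nabla\cdot u=0,
\end{equation}
with $\rho=1$ in the heavier fluid and $\rho=0$ in the lighter one. In the {\it stable regime}, the heavier fluid lies below the graph of a function $f(\cdot,t)$. The problem is invariant under $f\mapsto \lambda^{-1}f(\lambda x,\lambda t)$, so the slope $|\nabla f|$ is a critical quantity.

Without a bottom, the stable problem is locally well-posed in Sobolev spaces \cite{CG} and for $C^1$ data \cite{CNX}. Steep interfaces can overturn and then lose smoothness \cite{CCFGL,CCFG}, but small slopes are harmless: in $\bbR^3$ they obey a maximum principle and yield global smooth solutions \cite{CCGRS,Cam}. Local well-posedness also holds when there is a bottom that the interface does not touch \cite{NP}. (For smooth densities, blow-up for \eqref{1.1} in two dimensions was recently obtained in \cite{Dai,Zhe} by a very different mechanism.)

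Zlato\v s discovered that contact with the bottom changes this picture. He developed a local theory on the half-plane that allows contact \cite{Z1}, and proved that arbitrarily small interfaces which touch the bottom leave $C^{2,\gamma}$ in finite time \cite{Z2}. This singularity is detected by a subcritical norm. The critical one does not grow at all, because a central result of \cite{Z2} is a maximum principle for slopes up to $\frac 3{10}$. One may therefore ask whether small smooth data can ever break down at the critical level.

We show that they do in the physical dimension three. By Theorem \ref{T1} below, {\it every axisymmetric interface with a dry disc at its center and a positive height at infinity loses $C^1$ regularity in finite time.} (We call a point dry if $f$ vanishes there.) This cannot be repaired by passing to weak solutions with small slopes. Moreover, arbitrarily small {\it positive} data can attain a slope of order one. So no bound on the slope that tends to zero with the $C^k$ norm of the data holds on the half-space, in contrast with both the half-plane and the whole space.

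The overall scheme comes from \cite{Z2}: contact with the bottom must end, but it cannot end while the solution is regular. Our first ingredient is Theorem \ref{T3}, which shows that the dry set has measure zero after an explicit time, whatever the slope. The second and main one is Theorem \ref{T2}, which shows that a dry disc cannot close while the slope near its center is small. For smooth interfaces, contact persists because the fluid velocity is Lipschitz along the bottom. This reason is absent for $C^1$ interfaces, and we use a different one.

Thin layers with small slopes are formally described by the porous medium equation $v_t=\frac12\Delta v^2$ \cite{HW}. For this equation, Aronson and Graveleau \cite{AG} found self-similar solutions in which a radial hole closes with infinite speed, and Angenent and Aronson \cite{AA} used intersection comparison to show that they describe radial hole filling in general. On the other hand, a Muskat interface with a small slope can only advance slowly. To get a contradiction, we zoom in on a hypothetical closing point and prove convergence to the porous medium equation, together with control of the dry region. We do this for merely Lipschitz weak solutions, without a comparison principle, and while the slope may be much larger than the aspect ratio of the layer. Our last ingredient is Theorem \ref{T4}, which provides solutions to which these results apply.

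Let us say what is not proved here. We do not decide whether the loss of $C^1$ regularity is a corner with a bounded slope or involves a vertical tangent, and we do not address uniqueness. Axisymmetry is essential to the argument, and elongated holes are expected to close differently \cite{AABL}. Our results also do not settle the question, emphasized in \cite{Z2}, of singularities with bounded slopes for two fluids on the whole plane.

\head{Basic setup.}
We work on $\bbR^2\times\bbR^+$, with $u_3=0$ on the bottom and $\rho=\one_{\{0<z<f(x,t)\}}$. We let $B_R$ be the disc in $\bbR^2$ with radius $R$ and center 0. For $x,x'\in\bbR^2$ we write $y:=x-x'$ and $r:=|y|$, and define the $r$-dependent functions
\[
N(z):=(r^2+z^2)^{-1/2}, \qquad G(z):=zN(z), \qquad K(z):=zN(z)^3.
\]
Then $N'=-K$, $G'=r^2N^3$, and $\partial_rG=-rK$. For any function $g$ of $z$ we let
\[
g[a,b]:=g(a+b)+g(a-b)-2g(a).
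\]
The method of images gives $P(x,z)=-\frac1{4\pi}\int N[z,f(x')]\,dx'$ (we often drop $t$ from the notation). The horizontal flux below height $k$ is therefore
\[
J(x,k):=-\int_0^k\nabla_xP(x,z)\,dz=-\frac1{4\pi}\int_{\bbR^2}\frac y{r^2}\,G[k,f(x')]\,dx',
\]
and integrating the first equation in \eqref{1.1} in $z$ yields
\begin{equation} \label{1.2}
f_t+\nabla\cdot\big(J(x,f(x,t))\big)=0.
\end{equation}
For regular $f$ this is the contour equation
\[
f_t(x)=\frac1{4\pi}\,PV\int_{\bbR^2}\sum_\pm\frac{y\cdot(\nabla f(x)\pm\nabla f(x-y))}{\left(|y|^2+(f(x)\pm f(x-y))^2\right)^{3/2}}\,dy,
\]
which for $f$ independent of $x_2$ is, up to a constant factor, the equation from \cite{Z1,Z2}.

A {\it solution} on $[0,T]$ is any bounded continuous $f:\bbR^2\times[0,T]\to[0,\infty)$ with $\nabla f\in L^\infty$ that satisfies \eqref{1.2} in the sense of distributions. It has {\it limit} $f_\infty$ if $f(x,t)\to f_\infty$ as $|x|\to\infty$, uniformly in $t$. By \eqref{3.1} below, the integral defining $J$ converges absolutely and $|J(x,f(x))|\le C\|f\|_{L^\infty}$. It follows by mollification in $x$ that solutions with uniformly bounded $f$ and $\nabla f$ are equicontinuous, and their locally uniform limits are again solutions.

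We call $\psi\in C^\infty(\bbR^2)$ {\it admissible} if it is radial, non-negative, zero near the origin, and equal to a constant $\psi_\infty>0$ outside a bounded set.

\head{Main results.}
In the following theorems, $c_0>0$ is a small enough absolute constant.

\begin{theorem} \label{T1}
For each admissible $\psi$ there is $T_\psi<\infty$ such that the following hold.

(i) No radial solution on $[0,T_\psi]$ with $f(\cdot,0)=\psi$ and limit $\psi_\infty$ has $\nabla f$ continuous on $\bbR^2\times[0,T_\psi]$. In fact, for any such solution there is $t_*\in[0,T_\psi]$ such that the essential supremum of $|\nabla f|$ over each neighborhood of $(0,t_*)$ is at least $c_0$.

(ii) If $\|\nabla\psi\|_{L^\infty}<c_0$, then for each small enough $\delta>0$ there is $t_\delta\le T_\psi$ and a solution $f\ge\delta$ on $[0,t_\delta]$ with bounded $D^2f$ such that
\[
f(\cdot,0)=\psi+\delta \qquad\text{and}\qquad \|\nabla f(\cdot,t_\delta)\|_{L^\infty}=c_0.
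\]
\end{theorem}

{\it Remarks.}
1. Both parts apply to $\eps\psi$ with arbitrarily small $\eps>0$. For this datum, Theorem \ref{T4}(i) provides a solution with bounded curvature on a time interval with length of order $\eps^{-1}$, while the proof below gives $T_{\eps\psi}=O(\eps^{-2})$.
\smallskip

2. There is also an interpretation without a boundary. Consider three stably layered fluids in $\bbR^3$ with densities $0,1,2$, separated by the graphs of $f$ and $-f$. This density differs from the odd extension of $\rho$ by a function of $z$, so it generates the same velocity. Hence Theorem \ref{T1} applies to symmetric solutions of the three-fluid problem on the whole space.
\smallskip

Most of the paper is devoted to the next result. Note that the slope only needs to be small near the axis.

\begin{theorem} \label{T2}
Let $f$ be a radial solution on $[0,T]$ with $|\nabla f|\le c_0$ on $B_{R_0}\times[0,T]$ for some $R_0>0$. If $f(\cdot,0)$ vanishes near the origin, then $f$ vanishes on $B_R\times[0,T]$ for some $R>0$.
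\end{theorem}

The complementary result requires neither symmetry nor smallness.

\begin{theorem} \label{T3}
There is an absolute constant $C_0$ with the following property. Let $f$ be a solution on $[0,T]$ with limit $f_\infty>k_0>0$, and let $|\{f(\cdot,0)<k_0\}|\le Ak_0^2$ for some $A\ge1$. Then
\[
|\{f(\cdot,t)<k\}|\le C_0Ak^2 \qquad\text{whenever $0<k\le \tfrac{k_0}6$ and $C_0A^{3/2}k_0\le t\le T$.}
\]
\end{theorem}

Finally, we have the following existence result. We use the Frobenius norm for matrices.

\begin{theorem} \label{T4}
Let $\psi$ be admissible and let $\kappa_0:=\|D^2\psi\|_{L^\infty}$.

(i) If $\kappa_0\|\psi\|_{L^\infty}\le c_0$, then there is a radial solution on $[0,c_0\kappa_0^{-1}]$ with $f(\cdot,0)=\psi$, limit $\psi_\infty$, and $|D^2f|\le2\kappa_0$.

(ii) If $\|\nabla\psi\|_{L^\infty}<c_0$ and $\delta,T>0$, then there is $t_\delta\in(0,T]$ and a radial solution on $[0,t_\delta]$ with $f(\cdot,0)=\psi+\delta$, limit $\psi_\infty+\delta$, and bounded $D^2f$. It satisfies $\delta\le f\le\|\psi\|_{L^\infty}+\delta$ and $|\nabla f|\le c_0$, and either $t_\delta=T$ or $\|\nabla f(\cdot,t_\delta)\|_{L^\infty}=c_0$.
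\end{theorem}

We deduce Theorem \ref{T1} from the other three in Section \ref{S2}. Section \ref{S3} contains the basic identities for \eqref{1.2} and the proof of Theorem \ref{T3}. In Section \ref{S4} we reduce Theorem \ref{T2} to three lemmas, which are proved in Sections \ref{S5}--\ref{S7}, and Section \ref{S8} contains the proof of Theorem \ref{T4}. Constants $c,C>0$ may change from line to line and are absolute unless we say otherwise.

\section{Proof of Theorem \ref{T1}} \label{S2}

Let $k_0:=\frac12\psi_\infty$, $A:=\max\{1,k_0^{-2}|\{\psi<k_0\}|\}$, and $T_\psi:=C_0A^{3/2}k_0$.

If a solution from (i) admits no such $t_*$, then compactness of $[0,T_\psi]$ gives $R_0>0$ with $|\nabla f|\le c_0$ on $B_{R_0}\times[0,T_\psi]$. Then $f(\cdot,T_\psi)$ vanishes on a disc by Theorem \ref{T2}, which contradicts Theorem \ref{T3}. This also proves the first claim in (i), because a continuous gradient of a radial function vanishes at the origin.

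For (ii), let $f_\delta$ be the solution from Theorem \ref{T4}(ii) with $T=T_\psi$. If the claim fails, then $t_\delta=T_\psi$ along a sequence $\delta\to0$. A subsequence of $f_\delta$ converges locally uniformly to a radial solution $f$ on $[0,T_\psi]$ with $f(\cdot,0)=\psi$ and $|\nabla f|\le c_0$. Again $f(\cdot,T_\psi)$ vanishes on a disc. This is impossible because Theorem \ref{T3} gives $|\{f_\delta(\cdot,T_\psi)<k\}|\le C_0Ak^2$ for all small $k$, uniformly in $\delta$.

\section{Proof of Theorem \ref{T3}} \label{S3}

We begin with several facts that will be used throughout the paper.

\head{Bounds on the kernels.}
For $p\in\bbR^2$ and $a,b\ge0$ let
\[
M(y,p,a,b):=(y\cdot p)\,N^3[a,b]-K[a,b].
\]
Taylor's formula, homogeneity in $(r,z)$, and oddness of $G$ and $K$ give
\begin{equation} \label{3.1}
|G[a,b]|\le C\min\Big\{1,\frac{ab^2}{r^3}\Big\}, \qquad |K[a,b]|\le \frac{Cab^2}{r^5}, \qquad |N^3[a,b]|+r|\partial_rN^3[a,b]|\le\frac{Cb^2}{r^5}.
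\end{equation}
Let $f$ be radial, $|x|\le\frac R2$, and $\Sigma:=\int_{|x'|>R}f(x')^2|x'|^{-5}dx'$. Pairing $x'$ with $-x'$ and using \eqref{3.1}, we obtain
\begin{equation} \label{3.2}
\begin{split}
\bigg|\int_{|x'|>R}\frac y{r^2}\,G[a,f(x')]\,dx'\bigg| & \le Ca|x|\,\Sigma,
\\ \bigg|\int_{|x'|>R}M(y,p,a,f(x'))\,dx'\bigg| & \le C(a+|p||x|)\,\Sigma.
\end{split}
\end{equation}

Next, there is an absolute constant $\mu\in(0,\frac1{10}]$ such that for $a>0$ we have
\begin{equation} \label{3.3}
\partial_bM\ge \frac c{r^3}\min\Big\{1,\frac{ab}{r^2}\Big\} \qquad\text{when $|a-b|\le\frac r{10}$ and $|p|\le\mu\min\Big\{1,\frac ar\Big\}$.}
\end{equation}
Indeed, $K'(z)=r^{-3}g(z^2r^{-2})$ with $g(s):=(1-2s)(1+s)^{-5/2}$. Since $g'\le-c$ on $[0,1]$ and $g\le0$ on $[\frac12,\infty)$, the term $K'(a-b)-K'(a+b)$ in $\partial_bM$ obeys the claimed bound. The other term has size at most $C|p|r^{-3}\min\{1,\frac br\}$, so it can be absorbed if $\mu$ is small.

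When $a$ is near 1, we will separate the singular part of $M$ by writing
\begin{equation} \label{3.4}
M=\one_{\{r\le1\}}M^0+M^*, \qquad M^0:=(y\cdot p-a+b)\,N^3(a-b), \qquad M^*=(y\cdot p)\,Z_1-Z_0.
\end{equation}
Here $Z_0,Z_1$ are functions of $(a,b,r)$, and $Z_0(a,a,r)=K[a,a]$. For $a,b\in[\frac12,\frac32]$, they and all their derivatives in $(a,b)$ are $O((1+r)^{-5})$.

\head{Flux through a surface.}
Let $\phi\in C^{1,1/2}(\bbR^2)$ be positive. For fixed $x'$ and $b\ge 0$, the average of $G[\phi(x),b]$ over the circle $|x-x'|=r$ tends to $-1-\sgn(b-\phi(x'))$ as $r\to0$. Hence
\begin{equation} \label{3.5}
\nabla_x\cdot\Big(\frac y{r^2}\,G[\phi(x),b]\Big)=M(y,\nabla\phi(x),\phi(x),b)-2\pi\big(1+\sgn(b-\phi(x'))\big)\delta_{x'},
\end{equation}
and so \eqref{3.1} gives
\begin{equation} \label{3.6}
\int_{\bbR^2}M(y,\nabla\phi(x),\phi(x),b)\,dx=2\pi\big(1+\sgn(b-\phi(x'))\big).
\end{equation}
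The flux of $u$ through the graph of $\phi$, per unit horizontal area, is
\[
V_\phi(x):=-\one_{\{\phi(x)<f(x)\}}+\frac1{4\pi}\int_{\bbR^2}M(y,\nabla\phi(x),\phi(x),f(x'))\,dx'.
\]
Note that $\int_0^\infty|M|\,da\le C(1+|p|)r^{-1}$ and that $M=O(r^{-4})$ for large $r$. So the double integrals below that involve $V_{\phi+m}$ converge absolutely for almost all constants $m$. The next identity is of Kruzhkov type \cite{Kru}.

\begin{lemma} \label{L0}
Let $f$ be a solution, $\phi(x,t)\ge0$ smooth, $\chi\in C_c^\infty(\bbR^2)$, and $\Phi\in C^2(\bbR)$ with $\Phi'(0)=0$. Then
\[
\frac d{dt}\int\chi\,\Phi(f-\phi)\,dx=\int\!\!\int_0^{f-\phi}\!\Phi''(m)\Big[\big(J(x,f)-J(x,\phi+m)\big)\cdot\nabla\chi+\chi\big(V_{\phi+m}-\phi_t\big)\Big]dm\,dx.
\]
\end{lemma}

\begin{proof}
Since $f$ is Lipschitz in $x$ and $f_t$ is the divergence of a bounded field, the left-hand side equals
\begin{equation} \label{3.7}
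\int \Big[J(x,f)\cdot\nabla\big(\chi\Phi'(f-\phi)\big)-\chi\Phi'(f-\phi)\,\phi_t\Big]dx.
\end{equation}
Fix $x'$ and let $W(x):=\int_0^{f(x)-\phi(x)}\Phi''(m)\,G[\phi(x)+m,f(x')]\,dm$. This function is locally Lipschitz because $\int_\bbR(|G'|+|\partial_rG|)\,dz=4$, and its limit at $x'$ is $-2\int_0^{f-\phi}\Phi''(m)\one_{\{\phi+m<f\}}dm$, evaluated at $x'$. Therefore
\begin{align*}
\nabla_x\cdot\Big(\frac y{r^2}W\Big)=2\pi W(x')\,\delta_{x'} & +\Phi''(f-\phi)\,G[f(x),f(x')]\,\frac y{r^2}\cdot\nabla(f-\phi)
\\ & +\int_0^{f-\phi}\Phi''(m)\,M(y,\nabla\phi,\phi+m,f(x'))\,dm.
\end{align*}
We test this with $\frac1{4\pi}\chi$ and integrate in $x'$ to get
\[
\int\chi\,\Phi''(f-\phi)\,J(x,f)\cdot\nabla(f-\phi)\,dx=\int\!\!\int_0^{f-\phi}\Phi''(m)\big[\chi V_{\phi+m}-J(x,\phi+m)\cdot\nabla\chi\big]dm\,dx.
\]
Substitution into \eqref{3.7} finishes the proof.
\end{proof}

\head{Decay of the sublevel sets.}
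We apply Lemma \ref{L0} with $\phi\equiv f_\infty$, any $\Phi$ that vanishes near 0, and $\chi=1$ on a large disc. Let $Y(k,t):=\int(k-f)_+dx$ for $k<f_\infty$ and $Y(k,t):=\int(f-k)_+dx$ for $k>f_\infty$. For almost all $k>0$ we find that $Y_t(k,t)$ equals $-\int_{\{f<k\}}V_k\,dx$ and $\int_{\{f>k\}}V_k\,dx$, respectively. By \eqref{3.6}, the integral of $K[k,f(x')]$ over $x\in\bbR^2$ is 0 if $f(x')<k$ and $-4\pi$ if $f(x')>k$. Using this to rewrite the contribution of the pairs $(x,x')$ with $f(x),f(x')$ on the same side of $k$, we obtain in both cases
\begin{equation} \label{3.8}
Y_t(k,t)=-\frac1{4\pi}\iint_{\{f(x)<k<f(x')\}}\big(K[k,f(x)]-K[k,f(x')]\big)\,dx\,dx'.
\end{equation}
For $0\le a\le k\le b$, monotonicity of $N$ on $[0,\infty)$ gives
\begin{equation} \label{3.9}
\begin{split}
K[k,a]-K[k,b] & =K(k+a)+K(k-a)+K(b-k)-K(b+k)
\\ & \ge2k\big(N^3(2k)-N^3(b+k)\big)\ge0.
\end{split}
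\end{equation}
In particular, $Y(k,\cdot)$ is non-increasing.

We now iterate over levels, in the manner of De Giorgi. Pick $k_*\in[\frac{k_0}2,k_0]$ so that \eqref{3.8} holds for $k_*$ and for all $k_j:=3^{-j}k_*$ with $j\ge1$. With $A':=108A$ we have $Y(3k_1,t)\le A'k_1^3$ for all $t$.

Assume that $k=k_j$ and $Y(3k,t)\le A'k^3$ from some time on, and let $R:=\sqrt{A'}\,k$. Then $|\{f<2k\}|\le R^2$. So for each $x$, the set of all $x'$ with $R\le r\le2R$ and $f(x')\ge2k$ has area at least $R^2$. For these $x'$, the lower bound in \eqref{3.9} is at least $ck^3R^{-5}$, and hence
\[
Y_t(k,t)\le-cA^{-3/2}|\{f<k\}|\le-cA^{-3/2}k^{-1}Y(k,t).
\]
Since $Y(k,t)\le Y(3k,t)$, after an additional time $CA^{3/2}k_j$ we have $Y(3k_{j+1},t)\le A'k_{j+1}^3$. These times sum to at most $CA^{3/2}k_0$. Afterwards $|\{f<2k_j\}|\le A'k_j^2$ holds for all $j\ge1$, which proves Theorem \ref{T3}.

\section{Proof of Theorem \ref{T2}} \label{S4}

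We will use three lemmas. The first says that a thin layer spreads slowly.

\begin{lemma} \label{L1}
There is $c_1>0$ with the following property. Let $h\in(0,c_1]$ and $T\le c_1h^{-1}$. Let $f$ be a radial solution on $[0,T]$ that at all times satisfies
\[
|\nabla f|\le c_1 \quad\text{and}\quad f\le h \quad\text{on $B_4$}, \qquad\qquad \int_{|x|>4}f^2|x|^{-5}dx\le h.
\]
If $f(\cdot,0)\le\eta$ on $B_1$ for some $\eta\ge0$, then $f\le2\eta$ on $B_{1/2}\times[0,T]$.
\end{lemma}

The second identifies limits of thin layers as distributional solutions to
\begin{equation} \label{4.1}
v_t=\tfrac12\Delta v^2.
\end{equation}

\begin{lemma} \label{L2}
Let $I$ be an open interval, $\eps_n\to0^+$, $f_n$ radial solutions, and $v_n(x,t):=\eps_n^{-1}f_n(x,\eps_n^{-1}t)$. Assume that for each compact $I_0\subseteq I$ there is $\Lambda$ such that for large $n$, the function $v_n$ is defined and at most $\Lambda|x|^2$ on $\bbR^2\times I_0$. Assume also that, uniformly in $t\in\eps_n^{-1}I_0$,
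\begin{equation} \label{4.2}
\|\nabla f_n(\cdot,t)\|_{L^\infty(B_R)}\to0 \quad\text{for each $R$}, \qquad\qquad \int_{\bbR^2}f_n^2|x|^{-5}dx=o(\eps_n).
\end{equation}

(i) A subsequence of $v_n$ converges in $L^2_{\rm loc}(\bbR^2\times I)$ to a continuous solution $v$ to \eqref{4.1}.

(ii) If $v=0$ on $B_R\times I'$ for an open interval $I'\subseteq I$ and $[t',t'']\subseteq I'$, then along this subsequence $v_n\to0$ uniformly on $B_{R/2}\times[t',t'']$. If also $v_n(\cdot,t')=0$ on $B_R$, then $v_n(\cdot,t'')=0$ on $B_{R/16}$ for all large $n$.
\end{lemma}

The third concerns only \eqref{4.1}. Its second part is a version of the focusing phenomenon from \cite{AG,AA}. We need it for solutions that may grow at infinity, so we will give a full proof.

\begin{lemma} \label{L3}
Let $v\ge0$ be a continuous radial solution to \eqref{4.1} on $\bbR^2\times I$.

(i) If $I=\bbR$ and $v\le2|x|^2$, then $v\equiv0$.

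(ii) There are absolute constants $\beta\in(\frac12,1)$ and $c_2\in(0,\frac14)$ such that the following holds. If $I=(-1,0)$, $v\le\Lambda|x|^2|t|^{-1}$ for some $\Lambda$, and $v(\cdot,t_0)=0$ on $B_{1/2}$ for some $t_0\in I$, then $v(x,t)=0$ whenever $t\in[t_0,0)$ and $|x|\le c_2|t|^\beta$.
\end{lemma}

\head{A disc that closes does so slowly.}
Let $f$ be a counterexample to Theorem \ref{T2} with a small number $s$ in place of $c_0$. Let $\ell(t)$ be the largest $R\in[0,R_0]$ such that $f(\cdot,t)=0$ on $B_R$. There is $R_1>0$, depending on $f$, such that
\begin{equation} \label{4.3}
\text{if $0<R\le\min\{\ell(t_0),R_1\}$, then $\ell\ge\tfrac R2$ on $\big[t_0,t_0+\tfrac{c_1R}{5s}\big]\cap[0,T]$.}
\end{equation}
Indeed, as long as $f(0,t)\le sR$, we have $f\le s(R+|x|)$ on $B_{R_0}$. So if $R_1$ is small, then Lemma \ref{L1} applies to $R^{-1}f(Rx,t_0+Rt)$ with $h=5s$ and $\eta=0$. It gives $f(0,t)=0$, so by continuity the condition $f(0,t)\le sR$ holds on the whole interval.

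Let $T_*:=\sup\{t\in[0,T]\,|\,\inf_{[0,t]}\ell>0\}$. Since $\inf_{[0,T]}\ell=0$, it follows from \eqref{4.3} that $T_*>0$ and $\liminf_{t\nearrow T_*}\ell(t)=0$. Using \eqref{4.3} again, we get
\begin{equation} \label{4.4}
0<\ell(t)\le Cs\,(T_*-t) \qquad\text{for all $t<T_*$ close to $T_*$.}
\end{equation}
The function $\kappa(t):=\max_{x\neq0}f(x,t)|x|^{-2}$ is locally bounded on $[0,T_*)$. From the bound $f\le\min\{\kappa(t)|x|^2,s|x|\}$ on $B_{R_0}$ we obtain
\begin{equation} \label{4.5}
\int_{\bbR^2}f(x,t)^2|x|^{-5}dx\le Cs\,\kappa(t)+C\|f\|_{L^\infty}^2R_0^{-3}.
\end{equation}

If Theorem \ref{T2} fails for every $c_0>0$, then we have such solutions $f_n$ with $s_n\to0$, and with corresponding $R_{0,n},T_n,\ell_n,\kappa_n$ in place of $R_0,T_*,\ell,\kappa$. We will twice apply Lemma \ref{L2} to rescalings of $f_n$ around some times $t_n<T_n$. For each $n$ we may take $t_n$ as close to $T_n$ as we wish. We use this freedom to make our length scale $o(R_{0,n})$, and to make the last term in \eqref{4.5} smaller than $s_n(T_n-t_n)^{-1}$. This will ensure \eqref{4.2} in both applications.

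\head{An upper bound on $\kappa_n$.}
We claim that the numbers $\limsup_{t\nearrow T_n}(T_n-t)\kappa_n(t)$ are bounded for large $n$. Otherwise, after passing to a subsequence, we can choose $t_n$ with $(T_n-t_n)\kappa_n(t_n)>4n$.

We now use the doubling argument from \cite{PQS}. If there is $t$ with $|t-t_n|\le n\kappa_n(t_n)^{-1}$ and $\kappa_n(t)>2\kappa_n(t_n)$, we move to this $t$ and repeat. All times involved are within $\frac12(T_n-t_n)$ of $t_n$, and $\kappa_n$ is bounded there, so the process stops. It yields $t_n'$ such that $\bar\kappa_n:=\kappa_n(t_n')\ge\kappa_n(t_n)$, and $\kappa_n(t)\le2\bar\kappa_n$ when $|t-t_n'|\le n\bar\kappa_n^{-1}$.

Let the maximum defining $\bar\kappa_n$ be attained at $|x|=\lambda_n$. Then $\lambda_n^2\le\|f_n\|_{L^\infty}\bar\kappa_n^{-1}$, so we can arrange $\lambda_n=o(R_{0,n})$, and then $\eps_n:=\bar\kappa_n\lambda_n\le s_n$. Lemma \ref{L2} applies with $I=\bbR$ to the solutions $\lambda_n^{-1}f_n(\lambda_nx,t_n'+\lambda_nt)$, for which
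\[
v_n(x,t)=\bar\kappa_n^{-1}\lambda_n^{-2}f_n\big(\lambda_nx,t_n'+\bar\kappa_n^{-1}t\big)\le2|x|^2 \qquad\text{when $|t|\le n$.}
\]
The limit is 0 by Lemma \ref{L3}(i), so $v_n\to0$ locally uniformly along a subsequence by Lemma \ref{L2}(ii). But $v_n(x,0)=1$ when $|x|=1$. This contradiction proves the claim.

\head{The contradiction.}
There is now $\Lambda$ such that for each large $n$, both \eqref{4.4} and $(T_n-t)\kappa_n(t)\le\Lambda$ hold on some interval $[\tau_n,T_n)$, which we may take as short as we wish. Pick $t_n\in[\tau_n,T_n)$ so that
\begin{equation} \label{4.6}
\eps_n:=\frac{\ell_n(t_n)}{T_n-t_n}\ge\frac12\,\sup_{t\in[\tau_n,T_n)}\frac{\ell_n(t)}{T_n-t}.
\end{equation}
Then $0<\eps_n\le Cs_n$. Let $\lambda_n:=\ell_n(t_n)$ and apply Lemma \ref{L2} with $I=(-1,0)$ to the solutions $\lambda_n^{-1}f_n(\lambda_nx,T_n+\lambda_nt)$. This time $v_n\le\Lambda|x|^2|t|^{-1}$ and $v_n(\cdot,-1)=0$ on $B_1$. By Lemma \ref{L1} with $h=32\Lambda\eps_n$, there is $t_0\in(-1,-\frac12]$ such that $v_n=0$ on $B_{1/2}\times[-1,t_0]$ for all large $n$.

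Let $t_1\in(t_0,0)$ and $R:=c_2|\frac{t_1}2|^\beta$. Lemma \ref{L3}(ii) shows that the limit $v$ vanishes on $B_R\times(-1,\frac{t_1}2)$. So $v_n(\cdot,t_1)=0$ on $B_{R/16}$ for some large $n$ by Lemma \ref{L2}(ii). On the other hand, \eqref{4.6} shows that the dry disc of $v_n(\cdot,t_1)$ has radius at most $2|t_1|$. Thus $c_2|\frac{t_1}2|^\beta\le32|t_1|$, which is false for small $|t_1|$ because $\beta<1$. This proves Theorem \ref{T2}.

\section{Proof of Lemma \ref{L1}} \label{S5}

It suffices to consider $\eta\in(0,h]$. Fix a smooth non-decreasing $\zeta$ with $\zeta=0$ on $(-\infty,\frac34]$ and $\zeta=2$ on $[1,\infty)$, and let
\[
\phi(x,t):=e^{Lht}\big(\eta+h\,\zeta(|x|+Lht)\big).
\]
Here $L$ is a large absolute constant and $c_1\le\frac1{4L}$ is small. Then $\phi_t=Lh(\phi+|\nabla\phi|)$, we have $\phi\le2\eta$ on $B_{1/2}$, and $\phi>f$ on $B_4\setminus B_1$. For $m\in[0,\eta]$, the function $\phi_m:=\phi+m$ and its first two spatial derivatives are bounded by $\kappa:=Ch$, with $C$ independent of $L$. Let $E:=\{x\in B_1\,|\,f>\phi_m\}$. We will show that at each time and for almost all $m$,
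\begin{equation} \label{5.1}
\int_EV_{\phi_m}dx\le Ch\int_E(\phi_m+|\nabla\phi|)\,dx+\frac C\eta\int_E(f-\phi_m)\,dx.
\end{equation}
To see that this suffices, apply Lemma \ref{L0} with $\chi\in C_c^\infty(B_2)$ equal to 1 on $B_1$. Take a convex $\Phi$ that vanishes exactly on $(-\infty,0]$ and has $\Phi''$ supported in $[0,\eta]$. For large $L$, the first term on the right of \eqref{5.1} is at most $\int_E\phi_t\,dx$. Hence $\frac d{dt}\int_{B_1}\Phi(f-\phi)\,dx\le\frac C\eta\int_{B_1}\Phi(f-\phi)\,dx$, and so $f\le\phi$ on $B_1\times[0,T]$.

To prove \eqref{5.1}, we write $a:=\phi_m(x)$, $p:=\nabla\phi(x)$, and $M(b):=M(y,p,a,b)$. Let $\tilde f$ equal $\phi_m$ on $E$ and $f$ elsewhere, and let
\[
\tilde V(x):=-\frac12+\frac1{4\pi}\int_{\bbR^2}M(\tilde f(x'))\,dx'.
\]
For $x'\in E$, the integral of $M(f(x'))-M(\phi_m(x'))$ over $x\in\bbR^2$ is $2\pi$ by \eqref{3.6}. Therefore
\[
\int_E(V_{\phi_m}-\tilde V)\,dx=-\frac1{4\pi}\int_E\int_{\bbR^2\setminus E}\int_{\phi_m(x')}^{f(x')}M'(b)\,db\,dx\,dx'.
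\]
If $r\le\eta$ here, then $r\le a$ and $a-\kappa r\le b\le f(x)+c_1r\le a+c_1r$, so $M'(b)\ge0$ by \eqref{3.3}. If $r>\eta$, we use $|M'(b)|\le Cr^{-3}$. This produces the last term in \eqref{5.1}, and it remains to show that
\begin{equation} \label{5.2}
\tilde V(x)\le Ch\,(a+|p|) \qquad\text{for all $x\in E$.}
\end{equation}

Since $\phi_m\ge0$, we have $|p|^2\le2\kappa a$. Let $r_0:=\frac\mu4\sqrt{a/\kappa}\le1$. We split the integral in $\tilde V$ into three parts. The part with $|x'|>4$ is at most $Ch(a+|p|)$ by \eqref{3.2}. If $x'\in B_4$ and $r>r_0$, then $\tilde f(x')\le\phi_m(x')\le C\kappa r^2$. So \eqref{3.1} gives $|M(\tilde f(x'))|\le C\kappa^2(ar^{-1}+|p|)$, and this part is at most $C\kappa^2(a+|p|)$.

Finally, let $r\le r_0$. On $B_4$, the function $\tilde f=\min\{f,\phi_m\}$ has Lipschitz constant at most $\frac1{10}$, and $\tilde f(x)=a$. Hence $M(\tilde f(x'))\le M(\phi_m(x'))$ by \eqref{3.3}, and \eqref{5.2} will follow from
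\begin{equation} \label{5.3}
\int_{r\le r_0}M(\phi_m(x'))\,dx'=2\pi+O(\theta^2), \qquad\text{where $\theta:=\sqrt{\kappa a}\le \kappa$.}
\end{equation}
This claim is scale invariant, so we can rescale to $a=1$, $|D^2\phi_m|\le\theta^2$, and $r_0=\frac\mu{4\theta}\ge1$. Then $\phi_m(x')=1-p\cdot y+O(\theta^2r^2)$ and $|p|\le2\theta$. In \eqref{3.4} we thus have $M^0=O(\theta^2r^{-1})$ and
\[
M^*=-K[1,1]+(\text{an odd function of $y$})+O\big(\theta^2r^2(1+r)^{-5}\big).
\]
Since $\int_{r\le r_0}K[1,1]\,dy=-2\pi+O(\theta^3)$ by \eqref{3.6} and \eqref{3.1}, we obtain \eqref{5.3}.

\section{Proof of Lemma \ref{L2}} \label{S6}

We drop $n$ from $f_n$ and $\eps_n$, and fix a compact interval $I_0\subseteq I$ and a disc in which $x$ varies. In this section, constants may depend on these, on $\Lambda$, and on test functions. Let $a:=f(x)$ and $b:=f(x')$. For $r<1$ we have $a,b\le C\eps$ and $|a-b|\le sr$, where $s=o(1)$. The local dissipation will be measured by
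\[
D(x):=\int_{r<1}\frac{(a-b)^2}{r^3}\,\omega\,dx', \qquad\text{where } \omega:=\min\Big\{1,\frac{(a+b)^2}{r^2}\Big\}.
\]

\head{Proof of (i).}
For $k\in[0,a]$, we see from \eqref{3.1}, \eqref{3.2}, \eqref{4.2}, and oddness in $y$ that
\begin{equation} \label{6.1}
J(x,k)=-\frac1{4\pi}\int_{r<1}\frac y{r^2}\big(G[k,b]-G[k,a]\big)dx'+o(\eps^2).
\end{equation}
Since $G'$ is even, $|\partial_lG[k,l]|\le Cr^{-1}\min\{1,klr^{-2}\}$. So the integrand is bounded by $C|a-b|r^{-2}\omega$. As $\int_{r<1}r^{-1}\omega\,dx'\le C\eps$, the Cauchy--Schwarz inequality gives
\begin{equation} \label{6.2}
|J(x,k)|\le C\sqrt{\eps D(x)}+o(\eps^2).
\end{equation}

We next obtain a local energy estimate. Let
\[
S(a,b):=-\int_0^aK[k,b]\,dk=\int_0^a\!\!\int_0^b\big(K'(k-l)-K'(k+l)\big)\,dl\,dk.
\]
This is symmetric in $(a,b)$ and satisfies $|S(a,b)|\le C\min\{r^{-1},a^2b^2r^{-5}\}$, while \eqref{3.6} gives $\int S(a,a)\,dy=4\pi a$. Hence
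\[
4\pi\int_0^aV_k(x)\,dk=\int_{r<1}\big(S(a,b)-S(a,a)\big)dx'+o(\eps^3).
\]
We write the last integrand as
\[
-\tfrac12\big(S(a,a)+S(b,b)-2S(a,b)\big)+\tfrac12\big(S(b,b)-S(a,a)\big).
\]
The first parenthesis equals $\int_a^b\int_a^b(K'(k-l)-K'(k+l))\,dl\,dk$, which is at least $c(a-b)^2r^{-3}\omega$ by \eqref{3.3} with $p=0$. For the second one and any $\chi\in C_c^\infty(\bbR^2)$, we have
\[
\iint_{r<1}\chi(x)^2\big(S(b,b)-S(a,a)\big)dx'dx=\iint_{r<1}\big(\chi(x')^2-\chi(x)^2\big)S(a,a)\,dx'dx=O(\eps^3),
\]
because the term linear in $y$ cancels and $\int r^2|S(a,a)|\,dy\le Ca^3$. Now Lemma \ref{L0} with $\phi=0$, $\Phi(m)=\frac12m^2$, and the cut-off $\chi^2$, together with \eqref{6.2}, shows that
\[
\frac d{dt}\int\chi^2f^2dx\le-c\int\chi^2D\,dx+C\eps^{3/2}\int|\chi|\sqrt D\,dx+C\eps^3\le-\frac c2\int\chi^2D\,dx+C\eps^3.
\]
From now on we use the time variable of $v_n$. Integration of the last estimate shows that $\eps^{-3}D$ is bounded in $L^1_{\rm loc}(\bbR^2\times I)$. By \eqref{6.2}, we also have $\partial_tv_n+\nabla\cdot j_n=0$ with $j_n:=\eps^{-2}J(x,f)$ bounded in $L^2_{\rm loc}$.

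Let $w_n$ be the spatial mollification of $v_n^2$ by a radial mollifier supported in $B_\eps$. For $r<\eps$, the integrand in $D$ is at least $c\eps^{-5}(a^2-b^2)^2$. Therefore
\begin{equation} \label{6.3}
|\nabla w_n|^2\le C\eps^{-3}D \qquad\text{and}\qquad |w_n-v_n^2|\le Cs.
\end{equation}
Since $|v_n(x)-v_n(x')|^2\le|v_n(x)^2-v_n(x')^2|$, it follows that $v_n(\cdot+e,\cdot)-v_n$ is $O(|e|^{1/2})+o(1)$ in $L^4_{\rm loc}$, uniformly in small $e\in\bbR^2$. Spatial mollifications of $v_n$ on any fixed scale are equicontinuous in $(x,t)$ because of the bound on $j_n$. So a subsequence of $v_n$ converges in $L^2_{\rm loc}$ to a locally bounded radial $v\ge0$.

To identify $v$, let $H(b):=b\,(N(0)-N(2b))$. Then $0\le H(b)\le C\min\{br^{-1},b^3r^{-3}\}$ and $\int H(b)\,dy=4\pi b^2$. Direct computation gives
\[
G[a,b]-G[a,a]=H(a)-H(b)+\Big(G(a-b)-\frac{a-b}r\Big)-\frac12\,G[a+b,a-b].
\]
Each of the last two terms is bounded by $C(a-b)^2r^{-2}\sqrt\omega$. Their contribution to \eqref{6.1} with $k=a$ is thus at most
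\[
C\sqrt D\,\bigg(\int_{r<1}\frac{\min\{s^2r^2,C\eps^2\}}{r^3}\,dx'\bigg)^{1/2}\le C\sqrt{s\eps D},
\]
so their contribution to $j_n$ tends to 0 in $L^2_{\rm loc}$. For any smooth compactly supported vector field $X$, oddness in $y$ and Taylor expansion of $X$ yield
\begin{align*}
\frac1{4\pi}\iint_{r<1}X(x)\cdot\frac y{r^2}\big(H(b)-H(a)\big)dx\,dx' & =\frac1{4\pi}\iint_{r<1}\big(X(x)-X(x')\big)\cdot\frac y{r^2}\,H(b)\,dx\,dx'
\\ & =\frac12\int f^2\,\nabla\cdot X\,dx'+O(\eps^3|\ln\eps|).
\end{align*}
Hence $j_n\to-\frac12\nabla v^2$ in the sense of distributions, and $v$ solves \eqref{4.1}. Dahlberg and Kenig \cite{DK} proved that any non-negative distributional solution to \eqref{4.1} in $L^2_{\rm loc}$ is locally H\"older continuous (after modification on a null set), so (i) follows.

\head{Proof of (ii).}
The functions $w_n$ are radial, and by \eqref{6.3} they are locally bounded in $L^2_tH^1_x$. They also tend to 0 in $L^2(B_R\times I_0)$ for each compact $I_0\subseteq I'$. We use the one-dimensional inequality $\|w\|_{L^\infty}^2\le C_\delta\|w\|_{L^2}\|w\|_{H^1}$ on $B_R\setminus B_\delta$, and $v_n\le\Lambda\delta^2$ on $B_\delta$. Since $\delta>0$ is arbitrary, this gives
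\[
\int_{I_0}\|v_n(\cdot,t)\|_{L^\infty(B_R)}^2dt\to0.
\]
So each fixed subinterval of $I_0$ contains times $t_n$ with $\|v_n(\cdot,t_n)\|_{L^\infty(B_R)}\to0$. We apply Lemma \ref{L1} on the length scale $R$ and with $h=16\Lambda R\eps$. It shows that $v_n\le2\|v_n(\cdot,t_n)\|_{L^\infty(B_R)}$ on $B_{R/2}$ for all $t\in[t_n,t_n+\frac{c_1}{16\Lambda}]\cap I_0$. If $I_0$ is a neighborhood of $[t',t'']$, then finitely many such intervals cover $[t',t'']$, which proves the first claim.

The first claim now allows us to apply Lemma \ref{L1} on the length scale $\frac R8$, with $\eta=0$ and some $h=o(\eps)$. For large $n$, its conclusion covers all of $[t',t'']$. This proves the second claim.

\section{Proof of Lemma \ref{L3}} \label{S7}

In this section $r:=|x|$. We will work with the potential
\[
U(r,t):=\int_0^rv(\sigma,t)\,\sigma\ln\frac r\sigma\,d\sigma,
\]
which is $C^2$ in $r$ and satisfies $\Delta U=v$. We test \eqref{4.1} with mollifications of $\frac1{2\pi}(\ln \frac r{|\cdot|})_+$, and use continuity of $v$ and $v(0,t)=0$, to get
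\begin{equation} \label{7.1}
U_t=\tfrac12v^2.
\end{equation}

\head{Proof of (i).}
Since $0\le U\le Cr^4$, it follows from \eqref{7.1} that $\int_\bbR\int_{B_R}v^2dx\,dt<\infty$ for each $R$. So $U(R,t_j)\to0$ along some sequence $t_j\to\infty$. But $U$ is non-decreasing in $t$, and therefore $U\equiv0$.

\head{Proof of (ii).}
We first construct a self-similar annular mound that accelerates toward the origin. We claim that there are $\beta\in(\frac12,1)$, $\xi_*>1$, and a continuous $F\ge0$ on $[0,\infty)$ that is positive exactly on $(1,\xi_*)$ and satisfies there
\begin{equation} \label{7.2}
\xi FF'=\beta\xi^2F-(4\beta-1)\,m, \qquad\text{where } m(\xi):=\int_0^\xi\sigma F(\sigma)\,d\sigma.
\end{equation}
Differentiation turns this into
\begin{equation} \label{7.3}
\xi^{-1}(\xi FF')'=\beta\xi F'-(2\beta-1)F.
\end{equation}

Let $F=0$ on $[0,1]$. For small $\delta$ and all $\beta$ near 1, the map $F'\mapsto\beta\xi-(4\beta-1)\frac m{\xi F}$ is a contraction on the set of all $F'\in C([1,1+\delta])$ with $|F'-1|\le\frac12$. This gives a solution to \eqref{7.2} that depends continuously on $\beta$. Since $F'\le\beta\xi$, it can be continued for as long as it stays positive.

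Let first $\beta=1$, in which case $F'(\xi)=1-\frac12(\xi-1)+o(\xi-1)$ as $\xi\to1^+$. We will show that $F'$ becomes negative. Otherwise $F>0$ and $F'\ge0$ on $(1,\infty)$. With $Z:=\xi F'-F$, equation \eqref{7.3} and its derivative give
\[
FF''\le Z \qquad\text{and}\qquad FF'''=\Big(\xi-3F'-\frac F\xi\Big)F''-\frac{F'Z}{\xi^2}.
\]
If $Z<0$ somewhere, then from that point on $\frac F\xi$ decreases and $Z'=\xi F''\le\frac\xi FZ$. So $Z\to-\infty$ exponentially, contradicting $Z\ge-F\ge-C\xi$. Hence $Z\ge0$. Since $F''<0$ at points arbitrarily close to 1, the second relation now gives $F''<0$ on $(1,\infty)$. Then $F'\le1$ and $F\le\xi$, so $F'''\le\frac12F''$ for $\xi\ge8$. This forces $F''\to-\infty$, contradicting $F'\ge0$.

By continuous dependence, there is $\beta\in(\frac12,1)$ for which $F'<0<F$ at some point. From there on, $\xi FF'$ decreases by \eqref{7.3}. Thus $(F^2)'\le-c\xi^{-1}$ and $F$ vanishes at some finite $\xi_*$. This proves the claim.

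Now let $c_2:=\frac1{4\xi_*}$, fix any $T\in(t_0,0)$, and for $t\in[t_0,T)$ let
\[
\tau:=T-t, \qquad \xi:=\frac r{c_2\tau^\beta}, \qquad \bar v:=c_2^2\,\tau^{2\beta-1}F(\xi), \qquad \bar U:=c_2^4\,\tau^{4\beta-1}\int_0^\xi\frac{m(\sigma)}\sigma\,d\sigma.
\]
Then $\Delta\bar U=\bar v$, and $\bar v$ is supported in $c_2\tau^\beta\le r\le R(t):=\frac14\tau^\beta$. We have
\[
\bar U_t=c_2^4\,\tau^{4\beta-2}\bigg(\beta m(\xi)-(4\beta-1)\int_0^\xi\frac{m(\sigma)}\sigma\,d\sigma\bigg).
\]
By \eqref{7.2}, this equals $\frac12\bar v^2$ for $r\le R(t)$, and it decreases in $r$ afterwards. So $W:=U-\bar U$, which we consider for $r\in[0,\frac12]$, satisfies
\[
\Delta W=v-\bar v, \qquad W_t=\tfrac12(v^2-\bar v^2) \ \text{ for $r\le R(t)$}, \qquad W_t\ge0 \ \text{ for $r\ge R(t)$}, \qquad W(0,t)=0.
\]
This has two consequences at each time.
\smallskip

(a) At any local minimum of $W(\cdot,t)$ on $[0,\frac12]$ we have $W_t\ge0$.
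\smallskip

(b) If $r_1>0$ is a local maximum of $W(\cdot,t)$ and $W(r_2,t)<W(r_1,t)$ for some $r_2>r_1$, then $W_t(r_1,t)\le0$. Indeed, $rW_r$ is non-decreasing on $[R(t),\frac12]$, so we must have $r_1<R(t)$, and $v\le\bar v$ at $r_1$.
\smallskip

We use these to run an intersection comparison argument, in the spirit of \cite{AA}. We claim that
\begin{equation} \label{7.4}
\Theta(t):=\max_{0\le r_1\le r_2\le1/2}\min\{W(r_1,t),-W(r_2,t)\}\le0 \qquad\text{for all $t\in[t_0,T)$.}
\end{equation}
This holds at $t_0$ because $W(\cdot,t_0)\le0$. If it fails later, then for some $\delta>0$ there is a first time $t$ with $\Theta(t)=\delta(1+t-t_0)$. Take a maximizing pair at this time. Move $r_1$ to a maximum point of $W$ on $[0,r_2]$, and then move $r_2$ to a minimum point of $W$ on $[r_1,\frac12]$. The pair remains maximizing, and (a) and (b) give $W_t(r_1,t)\le0\le W_t(r_2,t)$. This contradicts $t$ being the first such time, so \eqref{7.4} holds.

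Assume now that $v(r,t_1)>0$ for some $t_1\in[t_0,T)$ and $r<r_1:=c_2(T-t_1)^\beta$. Then $W(\cdot,t_1)=U(\cdot,t_1)\ge0$ on $[0,r_1]$ and $W(r_1,t_1)>0$. So \eqref{7.4} gives $W(\cdot,t_1)\ge0$ on $[0,\frac12]$, and by (a) this persists on $[t_1,T)$. However, $U(R(t),t)\le C\Lambda|T|^{-1}\tau^{4\beta}$, while $\bar U(R(t),t)=c\,\tau^{4\beta-1}$ with $c>0$. This is a contradiction for small $\tau$. Hence $v(r,t)=0$ for $r\le c_2(T-t)^\beta$, and (ii) follows after taking $T\to0$.

\section{Proof of Theorem \ref{T4}} \label{S8}

\head{Approximate solutions.}
Let $X$ be the closure of $\bbR+C_c^\infty(\bbR^2)$ in $C^{1,1/2}(\bbR^2)$. For $f\in X$ with $\inf f>0$, it follows from \eqref{3.5} that $-\nabla\cdot(J(x,f))$ equals
\[
\calN[f](x):=-\frac12+\frac1{4\pi}\int_{\bbR^2}M\big(y,\nabla f(x),f(x),f(x-y)\big)\,dy.
\]
The term $M^0$ from \eqref{3.4} is the product of an $O(r^{-3/2})$ expression that is linear in $f$ and a smooth function of a difference quotient of $f$. The term $M^*$ is smooth in $(p,a,b)$, with derivatives $O((1+r)^{-4})$ when $a,b$ stay in a compact subset of $(0,\infty)$. So $\calN$ is a smooth map from $\{f\in X\,|\,\inf f>0\}$ to the space $C_0(\bbR^2)$ of continuous functions vanishing at infinity.

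The heat semigroup maps $C_0(\bbR^2)$ to $X$ with norm $O(t^{-3/4})$ as $t\to0$. So for $\nu,\delta>0$, the problem
\begin{equation} \label{8.1}
f_t=\nu\Delta f+\calN[f], \qquad f(\cdot,0)=\psi+\delta
\end{equation}
has a unique (hence radial) solution in $X$, which exists as long as $\|f\|_X+(\inf f)^{-1}$ stays bounded. The solution map is smooth and commutes with translations, so all spatial derivatives of $f$ are also continuous in time with values in $X$.

At a point where $\nabla f=0$ and $f=k$, we have $4\pi\calN[f]=\int(K[k,k]-K[k,f(x')])\,dx'$ by \eqref{3.6}. So \eqref{3.9} and the maximum principle give $\delta\le f\le\|\psi\|_{L^\infty}+\delta$. The viscosity only adds a non-positive term to Lemma \ref{L0} in the derivation of \eqref{3.8} when $\Phi$ is convex, so $\|f-\psi_\infty-\delta\|_{L^1}$ is non-increasing. For radial functions with uniformly bounded gradients, this implies uniform convergence to $\psi_\infty+\delta$ at infinity.

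Let $\Xi:=D^2f$, and at a fixed time let $\kappa:=\max|\Xi|$ be attained at $x$. We will prove that
\begin{align}
\Xi(x):D^2\calN[f](x) & \le C\kappa^3 && \text{if $\kappa\|f\|_{L^\infty}\le4c_0$,} \label{8.2}
\\ \Xi(x):D^2\calN[f](x) & \le C_{\delta,\psi}\,\kappa^2 && \text{if $\|\nabla f\|_{L^\infty}\le c_0$ and $\kappa\ge\max\{1,\delta^{-1}\}$.} \label{8.3}
\end{align}
Since $\Xi:\Delta\Xi\le0$ at $x$, these are upper bounds on $\frac12\frac d{dt}\kappa^2$ that do not depend on $\nu$.

For (i), we take small $\nu=\delta$. Then \eqref{8.2} gives $\kappa\le2\kappa_0$ on $[0,c_0\kappa_0^{-1}]$, and a subsequential limit as $\delta\to0$ is the desired solution. For (ii), we fix $\delta$ and stop the solution to \eqref{8.1} when its maximal slope reaches $c_0$, or at time $T$ if this comes earlier. Until then, $D^2f$ is bounded uniformly in $\nu$ by \eqref{8.3}. Hence $f$ and $\nabla f$ are equicontinuous, and they converge uniformly along a sequence $\nu\to0$ for which the stopping times converge to some $t_\delta$. This proves (ii), so it remains to obtain \eqref{8.2} and \eqref{8.3}.

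\head{The singular part.}
Let $a:=f(x)$, $b:=f(x')$, $p:=\nabla f(x)$, $q:=\nabla f(x')-p$, and $e:=q+\Xi(x)y$. Differentiating the integrand in $\calN[f]$ twice in $x$, with $y$ fixed, yields
\begin{equation} \label{8.4}
N^3[a,b]\;y\cdot\nabla\Xi(x)+\partial_bM\,\big(\Xi(x')-\Xi(x)\big)+Q,
\end{equation}
where $Q$ collects the remaining terms. The product of the first term with $\Xi(x)$ vanishes because $\nabla|\Xi|^2(x)=0$, so we ignore this term from now on. For the second we use
\[
\Xi(x):\big(\Xi(x')-\Xi(x)\big)\le-\tfrac12|\Xi(x')-\Xi(x)|^2.
\]
We split $Q=\one_{\{r\le1\}}Q^0+Q^*$ according to \eqref{3.4}. With $\odot$ the symmetrized tensor product,
\[
Q^0=-2(N^3)'(a-b)\;e\odot q+(y\cdot p-a+b)\,(N^3)''(a-b)\;q\odot q,
\]
so $|Q^0|\le C\kappa|e|r^{-3}+C\kappa^3r^{-1}$. Let $\calE_R:=\int_{r\le R}|\Xi(x')-\Xi(x)|^2r^{-3}dy$. Since $|e|$ is bounded by the integral of $|\Xi-\Xi(x)|$ over the segment from $x$ to $x'$, polar coordinates and the Cauchy--Schwarz inequality give
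\begin{equation} \label{8.5}
\int_{r\le R}\frac{|e|}{r^3}\,dy\le C\sqrt{R\,\calE_R} \qquad\text{and}\qquad \int_{r\le R}|Q^0|\,dy\le C\kappa\sqrt{R\,\calE_R}+C\kappa^3R.
\end{equation}

\head{Proof of \eqref{8.2}.}
As in \cite{Z1}, we use that positivity of $f$ implies $|\nabla f|^2\le2\kappa f$. In particular, the slope is small everywhere. By scale invariance we can assume that $a=1$, and then $\theta:=\sqrt\kappa$ is small and $|p|\le2\theta$. Let $r_0:=\frac\mu{4\theta}\ge1$. For $r\le r_0$ we have $b\in[\frac12,\frac32]$ and \eqref{3.3} applies. So in this region, the second term in \eqref{8.4} contributes at most $-c\,\calE$ to \eqref{8.2}, where
\[
\calE:=\int_{r\le r_0}\frac{|\Xi(x')-\Xi(x)|^2}{r^3(1+r)^2}\,dy.
\]

With $\partial:=\partial_a+\partial_b$ and $\Xi=\Xi(x)$, the chain rule gives
\[
Q^*=\partial M^*\,\Xi+\partial^2M^*\,p\odot p+2\,\partial\partial_bM^*\,p\odot q+\partial_b^2M^*\,q\odot q+2\,(\partial Z_1\,p+\partial_bZ_1\,q)\odot\Xi y.
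\]
We expand the coefficients around $b=1$, using $b-1=-p\cdot y+O(\theta^2r^2)$, $|q|\le\theta^2r$, and $q=-\Xi y+e$. For $r\le r_0$ this yields
\[
Q^*=-\partial Z_0(1,1,r)\,\Xi-\partial^2Z_0(1,1,r)\,p\odot p+(\text{an odd function of $y$})+O\bigg(\frac{\theta^4r^2+\theta|e|}{(1+r)^5}\bigg).
\]
By \eqref{3.6}, $\int Z_0(a,a,r)\,dy=-2\pi$ for all $a$. So the first two terms have integral 0 over $\bbR^2$, and hence $O(\theta^5)$ over $\{r\le r_0\}$. We also have $\calE_R\le4R^2\calE$ for $R\in[1,r_0]$, so summing \eqref{8.5} over dyadic $R$ gives $\int_{r\le r_0}|e|(1+r)^{-5}dy\le C\sqrt\calE$. Together with the bound on $Q^0$, we obtain
\begin{equation} \label{8.6}
\bigg|\int_{r\le r_0}Q\,dy\bigg|\le C\theta^4+C\theta\sqrt\calE.
\end{equation}

For $r>r_0$ let $\bar b:=\min\{\theta^2r^2,r\}$. Then $a,b\le C\bar b$ and $|p|,|\nabla f(x')|\le C\bar b\,r^{-1}$. By Taylor's formula, derivatives of order $j\le2$ in $(a,b)$ of $K[a,b]$ and $N^3[a,b]$ are bounded by $C\bar b^{\,3-j}r^{-5}$ and $C\bar b^{\,2-j}r^{-5}$, respectively. So the sum of the last two terms in \eqref{8.4} is bounded by $C\theta^2\bar b^2r^{-5}$, whose integral is at most $C\theta^4$. Combining this with \eqref{8.6}, we get
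\[
\Xi(x):D^2\calN[f](x)\le-c\,\calE+C\theta^3\sqrt\calE+C\theta^6\le C\theta^6,
\]
which is \eqref{8.2}.

\head{Proof of \eqref{8.3}.}
Here we follow the nonlinear lower bound method of \cite{CGSV}. This time we separate $M^0$ from $M$ on $\{r\le\delta\}$. Since $\delta\le f\le\|\psi\|_{L^\infty}+\delta$ and $\nabla f$ is bounded, the rest of $M$ contributes at most $C_{\delta,\psi}\kappa^2$ to \eqref{8.3}. For small $c_0$ we have $\partial_bM^0\ge\frac12r^{-3}$, and $|Q^0|\le C\kappa r^{-3}$ when $r\ge\kappa^{-1}$. By \eqref{8.5} with $R=\kappa^{-1}$, the contribution of $M^0$ is therefore at most
\[
-c\,\calE_\delta+C\kappa^{3/2}\sqrt{\calE_\delta}+C\kappa^3\le-\tfrac c2\,\calE_\delta+C\kappa^3.
\]
By the divergence theorem, the average of $\Xi(x')$ over $\{R<r<2R\}$ has norm at most $Cc_0R^{-1}$. This equals $\frac\kappa2$ for $R:=2Cc_0\kappa^{-1}$, and then $2R\le\delta$ if $c_0$ is small. It follows that $\calE_\delta\ge c\kappa^2R^{-1}\ge c\,c_0^{-1}\kappa^3$. So the contribution of $M^0$ is negative when $c_0$ is small. This proves \eqref{8.3}, and with it Theorem \ref{T4}.

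\end{document}
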